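# Fourier–Sato transform of factorizable sheaves and Lusztig's symmetries

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

**A. Setup and goals.** Bezrukavnikov, Finkelberg and Schechtman [BFS] realized the weight spaces of an irreducible module over a quantum group as vanishing cycles. The sheaves involved are intersection complexes on spaces of colored divisors on the line, and the function is the sum of the points. If each color is given its own complex weight in this sum, the vanishing cycles vary over the Cartan subalgebra and form a Fourier–Sato transform. For a root of unity and a restricted highest weight, Finkelberg and Schechtman [FS, §1.2] conjectured the following.

* The transform is smooth away from the root hyperplanes.
* Its stalks at the Weyl chambers are the weight spaces along a Weyl group orbit, and its half-monodromies are Lusztig's symmetries.

They worked out an example of type $A_2$. They also observed that the version with a formal parameter follows from Toledano Laredo's theorem on the Casimir connection [TL], which was extended to Kac–Moody algebras in [ATL]. The relation to Lusztig's symmetries is one of the motivations for the hyperbolic calculus of Finkelberg, Kapranov and Schechtman [FKS].

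There are two difficulties. Geometry only gives smoothness off a much larger arrangement than that of the roots. And the Weyl group does not act: the weights of one orbit come from spaces of different dimensions.

In this paper we prove the conjecture. We obtain it from a description of the transform for every diagonal braiding, over every field.

**B. The results.** Let $\chi$ be a symmetric bicharacter on $\mathbb Z^J$ and $\mathbf f$ its Nichols algebra. Write the Hilbert series of $\mathbf f$ as $\prod_\gamma(1-e^\gamma)^{-m_\gamma}$, and call $\gamma$ a *root* if $m_\gamma\ne0$. For an indivisible degree $\nu$, the intersection complex on the space of divisors of degree $\nu$ modulo translation has a transform living on the hyperplane $\nu^\perp$.

1. *Singularities* (Theorem 2.2). The transform is a local system $\mathcal L^\nu$ of rank $m_\nu$ near every covector $z$ such that $\nu$ is not a sum of two or more roots annihilated by $z$.
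2. *Monodromy* (Theorem 3.2). The stalks of $\mathcal L^\nu$ at generic real points are explicit subspaces of $\mathbf f_\nu$. The whole monodromy is given by restricting the bilinear form of $\mathbf f$ to pairs of these subspaces.
3. *Reflections* (Theorem 4.6). Every reflection of the Weyl groupoid gives an isomorphism between the corresponding local systems, up to an explicit twist of rank one.
4. *Lusztig's symmetries* (Theorem 5.3). The conjecture holds. More generally, it holds for all symmetrizable Kac–Moody algebras over any field, both away from roots of unity and at roots of unity with restricted highest weight, under condition (5.1).

As an application, in finite type over $\mathbb C$ the braid group acts completely reducibly on these irreducible modules, including at roots of unity (Corollary 5.6). We treat intersection complexes, that is, simple factorizable sheaves. The reformulation in [FS] in terms of Coxeter structures on the whole category is not addressed.

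The starting point for (2) is [FKS, Thm. 4.15], which presents the stalks of a transform both as kernels and as cokernels. We place the kernels at real covectors and the cokernels at imaginary ones. The evident map between them is then the parallel transport. The kernels resemble the cuspidal objects of [TW].

Three ingredients are known in substance, and are reproved in the form we need. Proposition 1.6 comes from [BFS] and [KS2]. The isomorphisms in Proposition 4.5(a) are those of Lusztig [L, Ch. 38] and Heckenberger [H]. The idea of finding a highest weight module inside a Nichols algebra with one more generator goes back to Rosso [R].

**C. Structure of the paper.** In §1 we define the sheaves and compute their hyperbolic stalks at the origin. The singularities of the transform are found in §2 by a calculation of Euler characteristics, and its monodromy in §3. Reflections are the subject of §4. In §5 we specialize to quantum groups.

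## 1. Real and complex data on spaces of colored divisors

**A. The Nichols algebra.** Fix a field $\mathbf k$, a finite set $J$ of colors, the lattice $\Lambda=\bigoplus_{j\in J}\mathbb Z\alpha_j$ with positive cone $\Lambda_+$, and a symmetric bicharacter $\chi:\Lambda\times\Lambda\to\mathbf k^\times$. We write $\gamma\le\nu$ if $\nu-\gamma\in\Lambda_+$.

Let ${}'\mathbf f$ be the free algebra on generators $\theta_j$ of degrees $|\theta_j|=\alpha_j$. Multiply in its tensor square by
$$(x\otimes y)(x'\otimes y')=\chi(|y|,|x'|)\,xx'\otimes yy',$$
and let $\Delta$ be the homomorphism making the $\theta_j$ primitive. As in [L, Ch. 1], there is a symmetric form with $(\theta_j,\theta_k)=\delta_{jk}$ and $(xy,u)=(x\otimes y,\Delta u)$. For words $\mathbf j=(j_1,\dots,j_n)$ and $\mathbf j'$, the corresponding monomials satisfy
$$(\theta_{\mathbf j},\theta_{\mathbf j'})=\sum_w\ \prod_{a<b,\ w(a)>w(b)}\chi(\alpha_{j_a},\alpha_{j_b}),\tag{1.1}$$
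where $w$ runs over the permutations with $j'_{w(a)}=j_a$ for all $a$.

The *Nichols algebra* $\mathbf f$ is the quotient of ${}'\mathbf f$ by the radical of this form. Reversal of words is an isometric anti-automorphism of $\mathbf f$. Define integers $m_\gamma$ by
$$H:=\sum_\gamma\dim\mathbf f_\gamma\cdot e^\gamma=\prod_{\gamma>0}(1-e^\gamma)^{-m_\gamma}.\tag{1.2}$$
A *root* is a degree $\gamma>0$ with $m_\gamma\neq0$.

**B. The sheaves.** Let $\nu>0$ be a sum of $n$ basis vectors. Let $\mathbb A^\nu$ be the affine space of divisors $D=\sum_a\gamma_a[t_a]$, where the $t_a\in\mathbb C$ are distinct, $\gamma_a>0$ and $\sum\gamma_a=\nu$. Let $X=X^\nu$ be its quotient by translations, identified with the divisors whose center of mass is $0$. The divisor $\nu[0]$ is the origin of $X$.

Stratify $X$ by the multiset $\{\gamma_a\}$, and let $\operatorname{Perv}(X)$ be the category of perverse sheaves smooth along this stratification. Numbering the points gives a finite map $\pi:\mathbb C^n/\mathbb C\to X$. It is a covering over each stratum, and the preimages of the strata are unions of strata of the braid arrangement.

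Let $X_{\mathbb R}$ be the set of divisors supported on $\mathbb R$, and let $\operatorname{Im}:X\to X_{\mathbb R}$ take imaginary parts of the points. The open stratum $X^\circ$ meets $X_{\mathbb R}$ in the cells
$$C_{\mathbf j}=\Big\{\sum_a\alpha_{j_a}[t_a]\ :\ t_1>\dots>t_n\Big\},$$
one for each word of degree $\nu$. We orient them by $(t_1,\dots,t_n)$.

Let $\mathcal J$ be the rank one local system on $X^\circ$, trivialized on each cell, in which the counterclockwise exchange of two neighboring points of colors $j,k$ acts by $-\chi(\alpha_j,\alpha_k)$. Denote by $\mathcal J_!$ and $\mathcal J_*$ the $!$- and $*$-extensions of $\mathcal J[n-1]$. Both are perverse, and the image of $\mathcal J_!\to\mathcal J_*$ is the intersection complex $\mathcal P=\mathcal P^\nu$.

We write $\mathcal F^*$ for the Verdier dual, $\operatorname{eu}(\mathcal F)$ for the stalkwise Euler characteristic, and $\int$ for integration against the Euler characteristic with compact supports. For complex constructible $\mathcal F$ we have $\operatorname{eu}(\mathcal F^*)=\operatorname{eu}(\mathcal F)$. If $Z$ is closed and semialgebraic, then $R\Gamma_Z(X,\mathcal F)$ is dual to $R\Gamma_c(Z,\mathcal F^*)$. Hence
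$$\operatorname{eu}R\Gamma_Z(X,\mathcal F)=\int_Z\operatorname{eu}(\mathcal F).\tag{1.3}$$

**C. The transform.** Put
$$\mathfrak h=\{z\in\operatorname{Hom}(\Lambda,\mathbb C):z(\nu)=0\},\qquad \langle z,D\rangle=\sum_a z(\gamma_a)t_a .$$
Let $Q\subset\mathfrak h\times X$ be the set $\operatorname{Re}\langle z,D\rangle\ge0$, with fibers $Q_z\subset X$. For $\mathcal F\in\operatorname{Perv}(X)$, the vanishing cycles of $\mathbf k\boxtimes\mathcal F$ along the pairing are
$$\Phi(\mathcal F)=\underline{R\Gamma}_Q(\mathbf k\boxtimes\mathcal F)\big|_{\langle\,,\,\rangle=0}.$$
The complex $\Phi(\mathcal F)[\dim\mathfrak h]$ is perverse [KaSha, Cor. 10.3.13]. We denote by $\widehat{\mathcal F}$ the restriction of $\Phi(\mathcal F)$ to $\mathfrak h\times\{0\}$.

**Lemma 1.4.** *(a) We have $\operatorname{eu}(\widehat{\mathcal F})(z)=\int_{Q_z}\operatorname{eu}(\mathcal F)$.*

*(b) On an open set where $\widehat{\mathcal F}$ is locally constant, $\widehat{\mathcal F}_z=R\Gamma_{Q_z}(X,\mathcal F)$. If a closed set $Z$ lies in $Q_z$ for all $z$ on a path in this open set, the maps $R\Gamma_Z(X,\mathcal F)\to\widehat{\mathcal F}_z$ commute with parallel transport along the path.*

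*(c) If $\mathcal F=\pi_*\mathcal G$, then $\widehat{\mathcal F}$ is dual to the pullback of the Fourier–Sato transform $\operatorname{FS}(\mathcal G^*)$ under the natural map $\mathfrak h\to(\mathbb C^n/\mathbb C)^*$.*

*Proof:* Let $p:\mathfrak h\times X\to\mathfrak h$ be the projection. Dilations contract $X$ to the origin and preserve $Q$ and the strata. So $\widehat{\mathcal F}=Rp_*\underline{R\Gamma}_Q(\mathbf k\boxtimes\mathcal F)$. By Verdier duality,
$$\widehat{\mathcal F}=R\mathcal Hom\big(Rp_!((\mathbf k\boxtimes\mathcal F^*)|_Q),\,\mathbf k\big).$$
The first argument has stalks $R\Gamma_c(Q_z,\mathcal F^*)$. All three claims follow by base change. For (b), use the restriction from $Q$ to the product of the path with $Z$. ∎

Suppose that $\nu$ is indivisible. Then the hyperplanes $z(\gamma)=0$ with $0<\gamma<\nu$ are proper. We denote their complement by $\mathfrak h^\circ$.

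**Proposition 1.5.** *Let $\mathcal F\in\operatorname{Perv}(X)$.*

*(a) For any $\nu$, the complex $E(\mathcal F):=R\Gamma_{X_{\mathbb R}}(X,\mathcal F)$ is concentrated in degree $0$.*

*(b) For indivisible $\nu$, the restriction $\widehat{\mathcal F}|_{\mathfrak h^\circ}$ is a local system in degree $0$.*

*In particular, both functors are exact.*

*Proof:* First let $\mathcal F=\pi_*\mathcal G$, with $\mathcal G$ perverse and smooth along the braid arrangement. Then (a) is the purity of hyperbolic stalks for real arrangements ([KS1], see [FKS, §1C]). For (b), the transform $\operatorname{FS}(\mathcal G^*)$ is perverse up to shift and smooth along the dual arrangement [FKS, Prop. 4.5]. Its generic stalk is a space of vanishing cycles, in degree $0$. The preimage of the generic stratum is $\mathfrak h^\circ$, so Lemma 1.4(c) applies.

Every local system $\mathcal E$ on a stratum is both a sub and a quotient of $\pi_*\pi^*\mathcal E$. Intermediate extension preserves injections and surjections, and commutes with $\pi_*$. So every simple $\mathcal F$ is both a sub and a quotient of some $\pi_*\mathcal G$.

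Both functors have bounded amplitude on $\operatorname{Perv}(X)$. Suppose that the largest degree $k$ which occurs is positive. It occurs for some simple $\mathcal F$. A sequence $0\to\mathcal K\to\pi_*\mathcal G\to\mathcal F\to0$ then produces cohomology of degree $k+1$ for $\mathcal K$, a contradiction. Negative degrees are excluded dually.

Finally, for simple $\mathcal F$ the sheaf $\widehat{\mathcal F}|_{\mathfrak h^\circ}$ is the image of a map of local systems. The general case follows by extensions. ∎

**D. The hyperbolic stalk at the origin.**

**Proposition 1.6.** *There are identifications $E(\mathcal J_!)={}'\mathbf f_\nu$ and $E(\mathcal J_*)={}'\mathbf f_\nu^*$ under which the natural map is the form (1.1). Therefore $E(\mathcal P)=\mathbf f_\nu$.*

*Proof:* The space $E(\mathcal J_*)$ is the top Borel–Moore homology of $X_{\mathbb R}\cap X^\circ$. It has the basis $[C_{\mathbf j}]$, which we take as the basis dual to $\theta_{\mathbf j}$.

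For $c\in C_{\mathbf j}$, the fiber $Y_c=\operatorname{Im}^{-1}(c)\simeq\mathbb R^n/\mathbb R$ is closed in $X$ and lies in $X^\circ$. Orient it by the real parts $(u_1,\dots,u_n)$ of the points. Trivialize $\mathcal J$ on it compatibly with $C_{\mathbf j}$ in the region $u_1>\dots>u_n$. This gives a class in $H^0_{Y_c}(X,\mathcal J_!)$.

Put $Z_c=\operatorname{Im}^{-1}([0,1]c)$. Scaling imaginary parts preserves the strata, and a half-open interval has no cohomology with compact supports. So $R\Gamma_{X_{\mathbb R}}\to R\Gamma_{Z_c}$ is an isomorphism on every object of $\operatorname{Perv}(X)$. We obtain a class $Y_{\mathbf j}\in E(\mathcal J_!)$. It is independent of $c$: apply the same argument to the triangle with vertices $0,c,c'$.

The cycle $\sqrt{-1}\,C_{\mathbf j'}$ defines a class in $H^0_{\sqrt{-1}X_{\mathbb R}}(X,(\mathcal J_!)^*)$. It can be paired with $Y_{\mathbf j}$, because $Z_c\cap\sqrt{-1}X_{\mathbb R}$ is compact. This cycle meets $Y_c$ in one transversal point if $\mathbf j'=\mathbf j$, and misses it otherwise. So the $Y_{\mathbf j}$ are independent. By (1.3), $\dim E(\mathcal J_!)$ is the number of words, so they form a basis. We identify $Y_{\mathbf j}$ with $\theta_{\mathbf j}$.

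In $X^\circ$, the chain $Z_c$ pushes $Y_c$ onto the union of the real cells, indexed by the orderings of the $u_a$. Each pair of points whose order is inverted is exchanged counterclockwise. It contributes $-\chi$ from the local system and $-1$ from the orientation. The resulting coefficients are those of (1.1). The last claim follows from the exactness of $E$. ∎

## 2. Singularities of the vanishing cycles

**A. The Euler characteristic calculation.** A series $G=\sum g_\gamma e^\gamma$ with $g_0=1$ defines a function $f_G$ on $\bigsqcup_\gamma\mathbb A^\gamma$ by
$$f_G\Big(\sum\gamma_a[t_a]\Big)=\prod_a g_{\gamma_a}.$$
Let $\mathcal P_{\mathbb A}^\gamma=\mathcal P^\gamma\boxtimes\mathbf k_{\mathbb C}[1]$ be the intersection complex on $\mathbb A^\gamma$.

**Lemma 2.1.** *(a) We have $\operatorname{eu}(\mathcal P^\gamma_{\mathbb A})=f_{1/H}$.*

*(b) For every $z\in\operatorname{Hom}(\Lambda,\mathbb C)$,*
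$$\sum_\gamma e^\gamma\int_{\mathbb A^\gamma\cap\{\operatorname{Re}\langle z,\cdot\rangle\ge0\}}f_{1/H}\ =\ G_z:=\prod_{z(\gamma)=0}(1-e^\gamma)^{m_\gamma}.$$

*Proof:* (a) Near a divisor $\sum\gamma_a[t_a]$, the local system is an external product. Hence the intersection complex is $\boxtimes_a\mathcal P_{\mathbb A}^{\gamma_a}$ there, and the Euler function is $f_G$ for some $G$. By Proposition 1.6 and (1.3), $\dim\mathbf f_\gamma$ is the integral of $f_G$ over the real divisors of degree $\gamma$. These form cells indexed by the ordered decompositions of $\gamma$. So $H=\sum_k(-1)^k(G-1)^k=1/G$.

(b) Let $\widehat G$ denote the left side with $f_G$ in place of $f_{1/H}$. The direct image of $f_G|_{\mathbb A^\gamma}$ under $\langle z,\cdot\rangle$ is a $\mathbb C^\times$-invariant function $a\,\delta_0+b\,\mathbf 1$ on $\mathbb C$. Its integral over a closed half-plane is $a$. The number $a$ is multiplicative under additive convolution on $\mathbb C$.

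The function $f_{GG'}$ is the convolution of $f_G$ and $f_{G'}$ under addition of divisors. Hence $G\mapsto\widehat G$ is multiplicative. A coefficient of $\widehat G$ involves only finitely many coefficients of $G$. By (1.2), it therefore suffices to treat $G=(1-e^\gamma)^{-1}$.

In this case $f_G$ is the indicator function of $\bigsqcup_k\gamma\cdot\operatorname{Sym}^k\mathbb C$. On the affine space $\operatorname{Sym}^k\mathbb C$ with $k>0$, the function $\langle z,\cdot\rangle$ is $z(\gamma)$ times a coordinate. So $\widehat G=G$ if $z(\gamma)=0$, and $\widehat G=1$ otherwise. ∎

**B. The result.** Let $\nu$ be indivisible. Call $z\in\mathfrak h$ *regular* if $\nu$ is not a sum of two or more roots annihilated by $z$, repetitions allowed. The regular points form a Zariski open set $\mathfrak h^{\rm reg}\supset\mathfrak h^\circ$.

**Theorem 2.2.** *Over $\mathfrak h^{\rm reg}$, the complex $\Phi(\mathcal P^\nu)$ is supported on $\mathfrak h^{\rm reg}\times\{0\}$. It is a local system $\mathcal L^\nu$ of rank $m_\nu$ there.*

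*Proof:* We compute its Euler characteristic at a point $(z,D)$, where $D=\sum\gamma_a[t_a]$. If the linear form $\langle\cdot,D\rangle$ on $\mathfrak h$ is nonzero, the pairing is a submersion along $\mathfrak h$, and the stalk vanishes.

Suppose this form is zero. Pull back to $\mathbb A^\nu$ and move each cluster of points to $0$. Near $D$ the situation becomes that of $\boxtimes_a\mathcal P_{\mathbb A}^{\gamma_a}$ near the origin of $\prod_a\mathbb A^{\gamma_a}$, with the function $\sum_a\langle z,D_a\rangle$. This model is invariant under dilations, so the proof of Lemma 1.4(a) applies to it. By Lemma 2.1 and the multiplicativity used in its proof,
$$\operatorname{eu}\Phi(\mathcal P)(z,D)=-\prod_a\big(\text{coefficient of }e^{\gamma_a}\text{ in }G_z\big).$$
For regular $z$, this is $0$ if $D\ne0$ and $m_\nu$ if $D=0$.

A perverse sheaf with zero Euler function vanishes, as one sees at a generic point of its support. This proves the claim about the support.

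Thus $\widehat{\mathcal P}|_{\mathfrak h^{\rm reg}}$ is perverse up to shift and has constant Euler function. Its vanishing cycles along any local holomorphic submersion have zero Euler function, so they vanish. By [KaSha, Prop. 8.6.4], its microsupport lies in the zero section. Hence it is a local system. ∎

**Remark 2.3.** Roots really do give singularities. Let $\nu=\alpha_0+\gamma$, where $\gamma$ is the smallest root on its ray and does not involve the color $0$. At a general point of the hyperplane $z(\gamma)=0$, the Euler characteristic of $\widehat{\mathcal P}$ is $m_\nu-m_\gamma\neq m_\nu$.

## 3. Monodromy

Throughout this section $\nu$ is indivisible, and $h,h',y$ are real points of $\mathfrak h^\circ$. The segment from $h$ to $\sqrt{-1}\,y$ lies in $\mathfrak h^\circ$.

**A. Arbitrary perverse sheaves.** We have $Q_{\sqrt{-1}y}=\{D:\langle y,\operatorname{Im}D\rangle\le0\}$. This set contains $X_{\mathbb R}$.

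**Proposition 3.1.** *Let $\mathcal F\in\operatorname{Perv}(X)$.*

*(a) The map $R\Gamma_{X_{\mathbb R}\cap Q_h}(X,\mathcal F)\to\widehat{\mathcal F}_h$ is an isomorphism.*

*(b) The transport from $h$ to $\sqrt{-1}\,y$ is the composite $\widehat{\mathcal F}_h\to E(\mathcal F)\to\widehat{\mathcal F}_{\sqrt{-1}y}$ of the maps that enlarge supports.*

*Proof:* (a) We must show that $R\Gamma_c(Q_h\setminus X_{\mathbb R},\mathcal F^*)=0$. It suffices to do so on each fiber $Q_h\cap\operatorname{Im}^{-1}(c)$ with $c\ne0$.

On this fiber, the points with the largest imaginary part have a total degree $\gamma$ with $0<\gamma<\nu$. Translating them horizontally preserves the strata, and changes $\operatorname{Re}\langle h,\cdot\rangle$ at the rate $h(\gamma)\ne0$. So the fiber is a product with a closed half-line along which the complex is constant. Its cohomology with compact supports vanishes.

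(b) The set $X_{\mathbb R}\cap Q_h$ lies in $Q_z$ for every $z$ on the segment. Apply Lemma 1.4(b). ∎

**B. The intersection complex.** Define
$$B_h=\sum_{h(\gamma)>0}\mathbf f_{\nu-\gamma}\,\mathbf f_\gamma\ \subset\ \mathbf f_\nu,\qquad K_h=B_h^\perp .$$

**Theorem 3.2.** *There are identifications*
$$\mathcal L^\nu_h=K_h,\qquad \mathcal L^\nu_{\sqrt{-1}y}=\mathbf f_\nu/B_y=K_y^*,$$
*under which the transport along the segment is the natural map $K_h\to\mathbf f_\nu/B_y$. In particular, $\mathbf f_\nu=K_h\oplus B_y$ for all $h$ and $y$. The transport along the broken line $h\to\sqrt{-1}\,y\to h'$ is the projection onto $K_{h'}$ along $B_y$.*

For adjacent chambers containing $h$ and $h'$, the choices $y=h$ and $y=h'$ give the two paths around the wall. Such paths generate the fundamental groupoid of $\mathfrak h^\circ$ [S]. So the theorem determines $\mathcal L^\nu$.

*Proof:* Call a word *$h$-good* if $h$ is positive on the degree of each nonempty proper initial segment. The monomials of the remaining words span $B_h$. On the cell $C_{\mathbf j}$,
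$$\langle h,D\rangle=\sum_{a<n}h(\alpha_{j_1}+\dots+\alpha_{j_a})\,(t_a-t_{a+1}).$$
So $C_{\mathbf j}\subset Q_h$ if $\mathbf j$ is $h$-good. Otherwise $C_{\mathbf j}\cap Q_h$ is empty or homeomorphic to a closed half-space.

By Proposition 3.1(a), the stalk $(\widehat{\mathcal J_*})_h\subset E(\mathcal J_*)$ is therefore spanned by the $h$-good cells. By (1.3), the rank of $\widehat{\mathcal J_!}$ is the number of $y$-good words.

Suppose that $\mathbf j$ is not $y$-good. Choose $c\in C_{\mathbf j}$ with $\langle y,c\rangle<0$. Then $Q_{\sqrt{-1}y}$ contains both $Z_c$ and $\operatorname{Im}^{-1}([1,\infty)c)$. Cohomology supported in the latter set is zero. So $Y_{\mathbf j}$ maps to zero in $(\widehat{\mathcal J_!})_{\sqrt{-1}y}$.

The map from $E(\mathcal J_!)$ to this stalk is onto, by Proposition 3.1(b). Counting dimensions, we see that its kernel is exactly the span of these $Y_{\mathbf j}$.

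Proposition 3.1(b) also gives a functorial decomposition
$$E(\mathcal F)=\widehat{\mathcal F}_h\oplus\operatorname{Ker}\big(E(\mathcal F)\to\widehat{\mathcal F}_{\sqrt{-1}y}\big).$$
Apply it to $\mathcal J_!\twoheadrightarrow\mathcal P\hookrightarrow\mathcal J_*$. The first summand for $\mathcal P$ is the intersection of $\mathbf f_\nu$ with the first summand for $\mathcal J_*$, which is $K_h$. The second is the image of the second summand for $\mathcal J_!$, which is $B_y$. ∎

**Corollary 3.3.** *If $\mathbf k=\mathbb C$, then $\mathcal L^\nu$ is semisimple for every $\chi$.*

*Proof:* The sheaf $\mathcal P$ is a direct summand of $\pi_*\mathcal G$, where $\mathcal G$ is the intersection complex of $\pi^*\mathcal J$. As $\mathcal G^*$ is simple, so is its Fourier–Sato transform. On the generic stratum this transform is therefore an irreducible local system or zero.

By Mochizuki's theorem [M], the pullback of a semisimple local system under a morphism of smooth quasi-projective varieties is semisimple. Lemma 1.4(c) shows that $\mathcal L^\nu|_{\mathfrak h^\circ}$ is semisimple. Finally, $\pi_1(\mathfrak h^\circ)\to\pi_1(\mathfrak h^{\rm reg})$ is onto. ∎

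## 4. Reflections

**A. Generalities on one color.** Fix $i\in J$. Put $\alpha=\alpha_i$, $\theta=\theta_i$, $q=\chi(\alpha,\alpha)$ and $\kappa(\gamma)=\chi(\alpha,\gamma)$. We also write $\kappa$ for the operator $x\mapsto\kappa(|x|)x$.

Let $(k)_q=1+q+\dots+q^{k-1}$. Since $(\theta^k,\theta^k)=(k)_q!$, the power $\theta^k$ is nonzero exactly when $(k)_q!\ne0$. Sums over $k$ below are restricted to this range.

Let $l$ and $r$ be adjoint to left and right multiplication by $\theta$. They commute, and
$$l(xy)=l(x)y+\kappa(|x|)\,x\,l(y),\qquad r(xy)=\kappa(|y|)\,r(x)y+x\,r(y).$$
Put
$$R=\operatorname{Ker}r,\quad L=\operatorname{Ker}l,\quad Fx=\theta x-\kappa(|x|)x\theta,\quad \bar Fx=x\theta-\kappa(|x|)\theta x .$$
Reversal of words exchanges $(R,l,F)$ with $(L,r,\bar F)$. So every statement below has a *mirror* statement.

The subalgebra $R$ is stable under $F$ and $l$. The operator $F$ obeys the same Leibniz rule as $l$, and on $R$ we have
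$$lF-qFl=1-\kappa^2,\qquad (Fx,y)=(x,ly).\tag{4.1}$$
For $j\ne i$ it follows that
$$lF^k\theta_j=(k)_q\big(1-q^{k-1}\kappa(\alpha_j)^2\big)F^{k-1}\theta_j .$$
We assume that for each $j\neq i$ this coefficient vanishes for some $k\ge1$, and let $d_j+1$ be the least such $k$. The assumption is automatic if $q\ne1$ is a root of unity.

The element $F^{d_j+1}\theta_j$ is zero. Indeed, it is killed by $l$ and $r$, and every word of its degree begins or ends with $\theta$. Let $S_j$ be the string with basis $F^k\theta_j$, $0\le k\le d_j$, and put $S=\bigoplus_j S_j$.

For $x\in R$ we have $\theta x=Fx+\kappa(|x|)x\theta$ and $r(x\theta^k)=(k)_q\,x\theta^{k-1}$. These identities show that $S$ generates $R$ and that $\mathbf f=\bigoplus_kR\theta^k$. In particular, the form is nondegenerate on $R=(\mathbf f\theta)^\perp$.

Let $P_R$ and $P_L$ be the orthogonal projections onto $R$ and $L$. Their kernels are $\mathbf f\theta$ and $\theta\mathbf f$. We have $x=\sum_kP_R(r^kx)\theta^k/(k)_q!$ and $P_R(\theta x)=FP_Rx$. Together with the mirror statements, this gives
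$$P_R(xy)=\sum_k\frac{P_R(r^kx)\cdot F^kP_Ry}{(k)_q!},\qquad P_L(xy)=\sum_k\frac{\bar F^kP_Lx\cdot P_L(l^ky)}{(k)_q!}.\tag{4.2}$$
We also have
$$\begin{aligned}&\bar FP_L=-P_LF\kappa^{-1},&&rP_L=-\kappa P_Ll&&\text{on }R,\\ &FP_R=-P_R\bar F\kappa^{-1},&&lP_R=-\kappa P_Rr&&\text{on }L.\end{aligned}\tag{4.3}$$
The first identity comes from $P_L(x\theta)=\bar FP_Lx$. The third is its mirror, and the other two are their adjoints.

By adjunction from associativity, $\Delta R\subset\mathbf f\otimes R$ and $(r\otimes1)\Delta=(1\otimes l)\Delta$. For $x\in R$ put $\Delta_Rx=(P_R\otimes1)\Delta x=\sum x_1\otimes x_2$. Then $\Delta x=\sum_k\sum x_1\theta^k\otimes l^kx_2/(k)_q!$. Multiplying two such expressions, we find
$$\Delta_R(xy)=\sum(x_1\otimes1)\,\sigma(x_2\otimes y_1)\,(1\otimes y_2),\qquad \sigma(u\otimes w)=\sum_k\frac{\chi(|u|-k\alpha,|w|)}{(k)_q!}\,F^kw\otimes l^ku.\tag{4.4}$$
The products in (4.4) are taken componentwise. Elements of $S$ are primitive for $\Delta_R$, by degree. Also $(xy,u)=(x\otimes y,\Delta_Ru)$ for $x,y,u\in R$.

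**B. The algebraic result.** The *reflection* $\mathbf f'$ of $\mathbf f$ is the Nichols algebra attached to the same $\Lambda$ and $\chi$, with the new basis
$$\alpha_i'=-\alpha,\qquad \alpha'_j=\alpha_j+d_j\alpha\quad(j\ne i).$$
Primes refer to $\mathbf f'$. In particular, $\kappa'=\kappa^{-1}$.

**Proposition 4.5.** *Let $\epsilon\in\mathbf k^\times$.*

*(a) There is a degree preserving algebra isomorphism $T:R\to L'$ with*
$$r'T=\epsilon^{-1}T\kappa^{-1}F,\qquad \bar F'T=\epsilon\,T\kappa^{-1}l .$$
*It is unique up to a scalar on each string $S_j$, and these scalars can be chosen freely. Moreover, $(Tx,Ty)=\psi(|x|)(x,y)$ for a character $\psi$ of $\Lambda$.*

*(b) Given $T$, there is an isomorphism $\tau:L\to R'$ as in the mirror of (a), with constant $q\epsilon$, such that*
$$\tau P_L=P'_R\,T\quad\text{on }R.$$
*Its character is $\eta\psi$, where $\eta(\alpha)=q^2$ and $\eta(\alpha_j)=\prod_{k=1}^{d_j}\kappa(\alpha_j+k\alpha)^{-2}$.*

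*Proof:* (a) Put $\rho=\epsilon^{-1}\kappa^{-1}F$ and $\varphi=\epsilon\kappa^{-1}l$. They obey the same Leibniz rule as $r'$ and $\bar F'$. By (4.1),
$$\rho\varphi-q\varphi\rho=1-\kappa^{-2},$$
which is the relation satisfied by $r'$ and $\bar F'$ on $L'$.

The vector $F^{d_j}\theta_j$ has degree $\alpha_j'$, is killed by $\rho$, and generates $S_j$ under $\varphi$. On $S_j$, the kernel of $\rho$ is the line spanned by this vector. Comparing the constants in the two strings gives $d'_j=d_j$. It also gives an intertwiner $T$ from $S_j$ to the span of the $\bar F'^k\theta_j'$, unique up to a scalar.

The graded pieces of $S$ are lines. So $(Tx,Ty)=\psi(|x|)(x,y)$ on $S$ for some nonzero numbers $\psi(\gamma)$. The adjunctions of $F$ with $l$ and of $\bar F'$ with $r'$ give $\psi(\gamma+\alpha)=q\epsilon^2\psi(\gamma)$. Hence $\psi$ extends to a character with $\psi(\alpha)=q\epsilon^2$.

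The mirror of (4.4) for $L'$ involves the operator
$$\sigma'(u\otimes w)=\sum_k\frac{\chi(|u|,|w|+k\alpha)}{(k)_q!}\,r'^kw\otimes\bar F'^ku .$$
We have $\rho^kw\otimes\varphi^ku=\kappa(|u|+|w|)^{-k}F^kw\otimes l^ku$. So substituting $\rho,\varphi$ for $r',\bar F'$ turns $\sigma'$ into $\sigma$.

Let $A$ be the tensor algebra of $S$. Let $p:A\to R$ and $p':A\to L'$ be the surjections extending the identity and $T$. Extend $F$ and $l$ to $A$ by the Leibniz rule, and define $\sigma$ on $A\otimes A$ by (4.4). Define a coproduct on $A$ by induction on tensor length, using (4.4) with $x\in S$. By the preceding paragraph, it lifts the coproducts of both $R$ and $L'$.

On each of these algebras, the form is determined by the coproduct and by its restriction to the generators. So induction on length gives
$$(p'x,p'y)=\psi(|x|)(px,py).$$
Both forms are nondegenerate, so $\operatorname{Ker}p=\operatorname{Ker}p'$. This defines $T$ and proves (a).

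(b) Put $\Theta=P_R'T$. From (a) and (4.3) we get
$$F'\Theta=-q\epsilon\,\Theta l,\qquad r'T=(q\epsilon)^{-1}TF\kappa^{-1}.$$
By (4.3), $P_L$ maps $S$ isomorphically onto the mirror strings. On these strings, the map $\tau_0=\Theta P_L^{-1}$ satisfies $F'\tau_0=q\epsilon\,\tau_0\kappa^{-1}r$. So we can choose $\tau$ with constant $q\epsilon$ that agrees with $\tau_0$ on the vectors $\bar F^{d_j}\theta_j$, and then $\tau P_L=\Theta$ on all of $S$.

For $x,y\in R$, formulas (4.2) and (4.3) and the two displayed identities give
$$P_L(xy)=\sum_k\frac{(-1)^k}{(k)_q!}\,P_L\big((F\kappa^{-1})^kx\big)\,P_L(l^ky),$$
$$\Theta(xy)=\sum_k\frac{(-1)^k}{(k)_q!}\,\Theta\big((F\kappa^{-1})^kx\big)\,\Theta(l^ky).$$
Since $\tau$ is multiplicative, $\tau P_L=\Theta$ follows by induction on length.

The character of $\tau$ takes the value $q(q\epsilon)^2$ on $\alpha$, so $\eta(\alpha)=q^2$. Further, $\tau\theta_j=P'_RT\theta_j$, and $T\theta_j$ is proportional to $\bar F'^{d_j}\theta_j'$. By (4.3),
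$$P'_R\bar F'^{d_j}\theta'_j=\pm\prod_{k=1}^{d_j}\kappa(\alpha_j+k\alpha)^{-1}\,F'^{d_j}\theta'_j .$$
Reversal is an isometry, so comparing norms gives $\eta(\alpha_j)$. ∎

In particular, $R$ and $L'$ have the same Hilbert series. Therefore $m'_\gamma=m_\gamma$ for $\gamma\notin\mathbb Z\alpha$.

**C. The topological result.** Let $\nu\ne\alpha$ be indivisible. Let $\mathcal L'^\nu$ be the local system attached to $\mathbf f'$, taken to be zero if $\nu$ is not in the new positive cone. It lives on an open subset of the same space $\mathfrak h$, although it generally comes from divisors with a different number of points.

**Theorem 4.6.** *On the common generic locus, with the hyperplane $z(\alpha)=0$ removed,*
$$\mathcal L'^\nu\simeq\mathcal L^\nu\otimes\mathcal K,$$
*where $\mathcal K$ is the pullback under $z\mapsto z(\alpha)$ of the rank one local system on $\mathbb C^\times$ with monodromy $\eta(\nu)^{-1}$.*

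*If $h(\alpha)<0$, then $\tau K_h=K'_h$. These identifications commute with transport along $h\to\sqrt{-1}\,y\to h'$ whenever $h,y,h'$ are all negative on $\alpha$.*

*Proof:* Let $h(\alpha)>0$. Then $B_h$ contains $\mathbf f_{\nu-\alpha}\theta$. By (4.2), $P_R(\mathbf f_{\nu-\gamma}\mathbf f_\gamma)$ lies in $\sum_{k\ge0}R_{\nu-\gamma-k\alpha}R_{\gamma+k\alpha}$. Hence $K_h$ is the orthogonal complement, inside $R_\nu$, of
$$\sum_{h(\gamma)>0}R_{\nu-\gamma}R_\gamma .$$
By the mirror argument, if $h(\alpha)<0$ the same description holds with $L$ in place of $R$.

These descriptions use only the graded algebra and its form. Since $\alpha'=-\alpha$, Proposition 4.5 gives $K_h'=TK_h$ for $h(\alpha)>0$, and $K'_h=\tau K_h$ for $h(\alpha)<0$.

We now compare the pairings $K_h\times K_y\to\mathbf k$ and $K'_h\times K'_y\to\mathbf k$. If $h(\alpha)$ and $y(\alpha)$ are both positive, they differ by the factor $\psi(\nu)$. If both are negative, the factor is $(\eta\psi)(\nu)$. For $x\in R_\nu$ and $x'\in L_\nu$,
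$$(Tx,\tau x')=(P'_RTx,\tau x')=(\tau P_Lx,\tau x')=(\eta\psi)(\nu)\,(x,x').$$
So the factor is $(\eta\psi)(\nu)$ in the two mixed cases as well.

By Theorem 3.2, the pairings are the transports along a generating set of paths. The four factors depend only on the quadrant traversed by $z(\alpha)$. They therefore define a local system on $\mathbb C^\times$, whose monodromy is their alternating product $\eta(\nu)^{-1}$. ∎

## 5. Applications to Lusztig's symmetries

**A. Background on quantum groups.** Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots $\alpha_i$, $i\in I$, Cartan matrix $(a_{ij})$ and Weyl group $W$. We use the conventions of [L]. Let $v\in\mathbf k^\times$ and $v_i=v^{\alpha_i\cdot\alpha_i/2}$. Let $\lambda$ be a dominant integral weight with coordinates $\lambda_i$. We assume
$$v_i^{2k}\ne1\quad\text{for }1\le k\le\max\{1,\ \lambda_i,\ -a_{ij}\ (j\neq i)\}.\tag{5.1}$$
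This holds if $v$ is not a root of unity. It also holds in the setting of [FS, §1.2], where $\mathfrak g$ is of finite type, the order $\ell>1$ of $v$ is prime to $6$, and $\lambda_i<\ell$.

Let $V(\lambda)$ be the simple module with highest vector $\xi$ over Lusztig's quantum group with divided powers, specialized at $v$. It carries the symmetries $T'_{i,\pm1}$ and $T''_{i,\pm1}$. We use the following facts [L, Chs. 5, 37, 39, 41].

* The $T'_{i,e}$ satisfy the braid relations, for each sign $e$.
* We have $T'_{i,-e}=(T''_{i,e})^{-1}$, and $T''_{i,e}$ is proportional to $T'_{i,e}$ on each weight space.
* The symmetries are compatible with the automorphisms of the quantum group bearing the same names, and for $j\neq i$
$$\begin{gathered}
T'_{i,1}(F_i)=-E_i\tilde K_i^{-1},\qquad T''_{i,1}(F_i)=-\tilde K_i^{-1}E_i,\\
T''_{i,1}(F_j)=\sum_{a+b=-a_{ij}}(-v_i)^aF_i^{(a)}F_jF_i^{(b)}=(-v_i)^{-a_{ij}}\,T'_{i,1}(F_j),\\
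T'_{i,1}\xi=F_i^{(\lambda_i)}\xi,\qquad T''_{i,1}\xi=(-v_i)^{\lambda_i}F_i^{(\lambda_i)}\xi .
\end{gathered}\tag{5.2}$$

**B. The main result.** Take $J=I\sqcup\{0\}$ and
$$\chi(\alpha_i,\alpha_j)=v^{-\alpha_i\cdot\alpha_j},\qquad\chi(\alpha_0,\alpha_i)=v_i^{\lambda_i},\qquad\chi(\alpha_0,\alpha_0)=1 .$$
Let $\beta\in\mathbb N^I$ and $\nu=\alpha_0+\beta$. Placing the point of color $0$ at the origin identifies $X^\nu$ with $\mathbb A^\beta$, and $\mathfrak h$ with $\operatorname{Hom}(\mathbb Z^I,\mathbb C)$. Then $\mathcal P^\nu$ and $\Phi(\mathcal P^\nu)$ are, up to shift, the sheaves $\mathcal I_\lambda^\beta$ and $\Phi_\lambda^\beta$ of [FS]. Let $\mathsf C\subset\mathfrak h$ be the open dominant real chamber.

**Theorem 5.3.** *Assume (5.1).*

*(a) Away from the hyperplanes of the positive roots of $\mathfrak g$ which are $\le\beta$, the complex $\Phi(\mathcal P^\nu)$ is a local system $\mathcal L$ on $\mathfrak h\times\{0\}$.*

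*(b) There are isomorphisms*
$$\iota_w:\mathcal L_{w\mathsf C}\to V(\lambda)_{w^{-1}(\lambda-\beta)},\qquad w\in W,$$
*with the following property. If $ws_i>w$, the half-monodromy from $w\mathsf C$ to $ws_i\mathsf C$ is $T'_{i,1}$ when the wall is passed with $\operatorname{Im}z(w\alpha_i)<0$. It is $T'_{i,-1}$ when the wall is passed with $\operatorname{Im}z(w\alpha_i)>0$. The reverse paths therefore act by $T''_{i,-1}$ and $T''_{i,1}$.*

We apply §4 to a color $i\in I$. Here $q=v_i^{-2}$, and (5.1) gives $d_j=-a_{ij}$ for $j\in I\setminus\{i\}$ and $d_0=\lambda_i$. The map $s_i:\alpha_j\mapsto\alpha'_j$ preserves $\chi$, and extends the usual reflection of $\mathbb Z^I$. So we identify $\mathbf f'$ with $\mathbf f$ by $\theta_j'\mapsto\theta_j$.

After this identification, $T:R\to L$ and $\tau:L\to R$ change degrees by $s_i$, and $T\kappa^{-1}=\kappa T$. The inverse $\tau^{-1}$ is an isomorphism as in Proposition 4.5(a), with constant $q\epsilon$. We assign the weight $\lambda-\beta$ to the degree $\alpha_0+\beta$. Then $\kappa=\tilde K_i$, and $s_i$ acts on weights in the usual way.

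*Proof of Theorem 5.3(a):* By Theorem 2.2, it suffices to show that every $\gamma\in\mathbb N^I$ with $m_\gamma\ne0$ is a positive integer multiple of a root of $\mathfrak g$.

If $\gamma$ is not a multiple of $\alpha_i$, then $s_i\gamma\in\mathbb N^I$ and $m_{s_i\gamma}=m_\gamma$. Lowering the height by reflections, we reach either a multiple of a simple root, or a degree that pairs nonpositively with all simple coroots. The support of such a degree is connected, because by (1.1) the series $H$ is multiplicative over orthogonal sets of colors. So in the second case it is an imaginary root [Kac, Thm. 5.4]. ∎

**C. The module and its symmetries.** Put $N=\bigoplus_\beta\mathbf f_{\alpha_0+\beta}$. We write $l_j,r_j,F_j$ for the operators of §4A attached to the color $j\in I$, and set
$$M=N\cap\bigcap_{j\in I}\operatorname{Ker}r_j .$$
For $h\in\mathsf C$, the space $B_h$ is the degree $\nu$ part of $\sum_{j\in I}N\theta_j$, and $K_h=M_\nu$. By Theorem 3.2, there is an orthogonal projection $\operatorname{pr}:N\to M$ with kernel $\sum_jN\theta_j$. The space $M$ is stable under $F_j$ and $l_j$, and $\operatorname{pr}(\theta_jx)=F_j\operatorname{pr}(x)$.

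**Lemma 5.4.** *Put $E_j=-(v_j-v_j^{-1})^{-1}\tilde K_j^{-1}l_j$. There is an isomorphism $M\simeq V(\lambda)$ sending $\theta_0$ to $\xi$ and respecting weights and the operators $E_j,F_j$.*

*Proof:* By (4.1) and the Leibniz rule, $E_j$ and $F_k$ satisfy the usual commutation relations on $M$. The vector $\theta_0$ generates $M$ under the $F_j$. As $l_j$ is adjoint to $F_j$ and the form is nondegenerate, no nonzero vector of lower weight is killed by all the $E_j$. These properties characterize a graded module for the commutation relations. So it remains to check them for $V(\lambda)$.

The higher Serre relations [L, §7.1] express $F_i^{(k)}F_j$ as an integral combination of the $F_i^{(a)}F_jF_i^{(k-a)}$ with $a\le-a_{ij}$. By (5.1), these $F_i^{(a)}$ are multiples of $F_i^a$, and $F_i^{(k)}\xi$ is a multiple of $F_i^k\xi$. By induction on length, the span of the vectors $F_{j_1}\cdots F_{j_s}\xi$ is stable under all $F_i^{(k)}$. So it is all of $V(\lambda)$. The second property follows from nondegeneracy of the contravariant form. ∎

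**Lemma 5.5.** *One can choose $T$ so that, on $M$,*
$$\operatorname{pr}\circ T=T'_{i,1},\qquad\operatorname{pr}\circ\tau^{-1}=T''_{i,1}.$$

*Proof:* First let $T$ be any isomorphism from Proposition 4.5(a), with constant $\epsilon$.

For $j\in I\setminus\{i\}$ and $x\in M$, the element $F_jx$ is a linear combination of $\theta_jx$ and $x\theta_j$, and both factors lie in $R$. Since $T$ is multiplicative and $\operatorname{pr}$ kills $Tx\cdot T\theta_j$, we get
$$\operatorname{pr}T(F_jx)=T(\theta_j)\cdot\operatorname{pr}Tx .$$
On the right, $T(\theta_j)$ acts through $\theta_k\mapsto F_k$.

Next, $TF=\epsilon\kappa^{-1}rT$. So (4.3) gives
$$P_RT\,F_i=-\epsilon\kappa^{-2}l\,P_RT=\epsilon(v_i-v_i^{-1})\,\tilde K_i^{-1}E_i\,P_RT .$$
On $R\cap N$ the projection $\operatorname{pr}$ commutes with $l$, because $M$ is stable under $l$ and its adjoint $F$. So the same identity holds for $\operatorname{pr}T$ on $M$.

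Let $F^{(d)}$ and $\bar F^{(d)}$ denote divided powers with respect to the symmetric $v_i$-factorials. For $j\in J\setminus\{i\}$ and $d=d_j$ we have $\kappa(\alpha_j+k\alpha)=v_i^{d-2k}$. The binomial formula and (4.3) give
$$\bar F^{(d)}\theta_j=\sum_{a+b=d}(-v_i)^a\theta^{(a)}\theta_j\theta^{(b)},$$
$$P_R\bar F^{(d)}\theta_j=(-v_i)^dF^{(d)}\theta_j,\qquad P_LF^{(d)}\theta_j=(-v_i)^d\bar F^{(d)}\theta_j .$$

Now choose
$$\epsilon=-v_i^2/(v_i-v_i^{-1}),\qquad T\theta_j=(-v_i)^{-d_j}\bar F^{(d_j)}\theta_j .$$
Comparing with (5.2), we see that $\operatorname{pr}T$ and $T'_{i,1}$ agree on $\theta_0$ and commute with every $F_j$ by the same rule. So they are equal on $M$.

For the same reason, $P_RT$ acts on each string $S_j$ as the rank one symmetry $T'_{i,1}$. It therefore sends $F^{(d)}\theta_j$ to $(-v_i)^d\theta_j$. The identity $\tau P_L=P_RT$ now yields $\tau^{-1}\theta_j=\bar F^{(d_j)}\theta_j$. The constant of $\tau^{-1}$ is $q\epsilon=-(v_i-v_i^{-1})^{-1}$. A second comparison with (5.2) gives $\operatorname{pr}\tau^{-1}=T''_{i,1}$. ∎

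**D. Proof of Theorem 5.3(b).** Write $\tau_i$ for the map $\tau$ chosen in Lemma 5.5. All real points below are taken off the rational hyperplanes.

*The first wall.* Let $h\in\mathsf C$ and $h'\in s_i\mathsf C$. Then $K_h=M_\nu$, and Theorem 4.6 gives an isomorphism $\tau_i:K_{h'}\to M_{s_i\nu}$.

Along the path through $\sqrt{-1}\,h$, the transport from $h'$ back to $h$ is $\operatorname{pr}$, by Theorem 3.2. So the transport from $h$ to $h'$, followed by $\tau_i$, is
$$(\operatorname{pr}\tau_i^{-1})^{-1}=(T''_{i,1})^{-1}=T'_{i,-1}.$$

Along the path through $\sqrt{-1}\,h'$, the transport from $h$ to $h'$ is the orthogonal projection onto $K_{h'}\subset L$. The map $\tau_i$ preserves orthogonality. So this transport, followed by $\tau_i$, is
$$\operatorname{pr}\tau_iP_L=\operatorname{pr}P_RT=\operatorname{pr}T=T'_{i,1}.$$
The first path passes the wall with $\operatorname{Im}z(\alpha_i)>0$, and the second with $\operatorname{Im}z(\alpha_i)<0$.

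*An arbitrary wall.* Let $w=s_{i_1}\cdots s_{i_k}$ be a reduced expression and let $h\in w\mathsf C$. Then $h$ is negative on $\alpha_{i_1}$, the point $s_{i_1}h$ is negative on $\alpha_{i_2}$, and so on. By Theorem 4.6, we can define
$$\iota_w=\tau_{i_k}\cdots\tau_{i_1}:K_h\xrightarrow{\ \sim\ }M_{w^{-1}\nu}=V(\lambda)_{w^{-1}(\lambda-\beta)} .$$

If $ws_i>w$, then a point $h'\in ws_i\mathsf C$ satisfies the same $k$ inequalities. So, by Theorem 4.6, the composite $\tau_{i_k}\cdots\tau_{i_1}$ carries the two transports from $h$ to $h'$ to the two transports from $w^{-1}h\in\mathsf C$ to $w^{-1}h'\in s_i\mathsf C$, in degree $w^{-1}\nu$. By the case of the first wall, they are $T'_{i,\pm1}$, provided that $\iota_{ws_i}$ is defined by the word $(i_1,\dots,i_k,i)$.

*Independence of choices.* Let $u_w$ be the transport from $\mathsf C$ to $w\mathsf C$ through the tube $\mathfrak h_{\mathbb R}-\sqrt{-1}\,\mathsf C$. This tube is convex and meets no root hyperplane. We have just shown that
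$$\iota_w\,u_w=T'_{i_k,1}\cdots T'_{i_1,1}.$$
By the braid relations, $\iota_w$ does not depend on the reduced expression. The same formula shows that it does not depend on the point $h\in w\mathsf C$. Theorem 5.3 is proved. ∎

**E. Consequences.**

**Corollary 5.6.** *Let $\mathfrak g$ be of finite type and $\mathbf k=\mathbb C$, and assume (5.1). Then for $e=\pm1$ the action of the braid group on $V(\lambda)$ by the operators $T'_{i,e}$ is completely reducible.*

*Proof:* By Theorem 5.3, a clockwise half-turn around a wall of type $i$ acts by $T'_{i,1}$ or $T''_{i,1}$, and these two operators are proportional on each weight space. So, up to scalars, the monodromy of $\mathcal L$ is the action of the pure braid group on $V(\lambda)_{\lambda-\beta}$ defined by the $T'_{i,1}$. Counterclockwise half-turns give the same statement for the $T'_{i,-1}$. These actions are semisimple by Corollary 3.3, and the pure braid group has finite index in the braid group. ∎

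**Remark 5.7.** For infinite-dimensional $\mathfrak g$, Lusztig's symmetries see only the Tits cone. The local system $\mathcal L$ is defined beyond it, and Theorem 3.2 also computes its monodromy around the hyperplanes of imaginary roots. Theorems 2.2 and 3.2 allow arbitrary values of $\chi(\alpha_0,\alpha_i)$, so they cover the intersection complexes for all highest weights, restricted or not.
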